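\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{{\bf Newton polytope and the number of real hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
How many different shapes can a nonsingular real hypersurface of given degree, or of given Newton polytope, have? This is the counting form of the first part of Hilbert's 16th problem, and it is the subject of this paper. The difficulty is already visible in $\RP^2$.

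A nonsingular real plane curve of degree $d$ has $O(d^2)$ ovals. Its topological type is the forest that records how they are nested, so there are at most $e^{O(d^2)}$ types. However, two curves with the same forest need not be {\it rigidly isotopic}, that is, joined by a path of nonsingular real curves of degree $d$. No such combinatorial code is known for rigid isotopy classes, nor for the topological types of hypersurfaces in higher dimension.

To fix notation, let $U_{n,d}$ be the space of nonsingular hypersurfaces of degree $d$ in $\CP^n$. It is the complement of the discriminant in $\CP^{N-1}$, where
\[
N=\binom{n+d}{n}.
\]
We consider three numbers.
\begin{itemize}
\item $I_n(d)$ is the number of homeomorphism types of pairs $(\RP^n,X(\R))$ with $X\in U_{n,d}(\R)$.
\item $R_n(d)$ is the number of connected components of $U_{n,d}(\R)$. These are the rigid isotopy classes, also called chambers.
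\item $B_n(d)=\dim H_*(U_{n,d}(\C);\Z/2)$.
\end{itemize}
By the Smith inequality, $I_n(d)\leq R_n(d)\leq B_n(d)$. The discriminant has degree $D=(n+1)(d-1)^n$, and the Milnor--Thom theorem gives roughly $D^N$ chambers at most. For fixed $n$ this reads $\log R_n(d)=O(d^n\log d)$.

One part of the moduli space is well understood. Near a large complex limit point, a hypersurface is governed by a triangulation of its Newton polytope. Its amoeba is then a thickening of the dual complex (for curves in toric surfaces, see Ruan \cite{Ru}), and its real part is given by Viro's patchworking \cite{Vi}. There are only $e^{O(d^n)}$ such limit points. The question is whether the rest of the moduli space, where no such description exists, is more complicated by the factor $\log d$ in the exponent.

We show that it is not. \textsf{For each fixed $n\geq2$, all three of $\log I_n(d)$, $\log R_n(d)$ and $\log B_n(d)$ have order $d^n$.} We also find the leading term when the dimension grows: \textsf{for all $n,d\geq2$, each of the three logarithms equals}
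\begin{equation}\label{main}
n\binom{n+d}{n}\Big(\log\min(n,d)+O(1)\Big),
\end{equation}
\textsf{with an absolute implied constant.} These statements are theorem \ref{proj}. The lower bounds come from an explicit construction, given in section 2.

The upper bounds come from a property of general projective hypersurfaces, proved in section 3 (theorem \ref{gauss}). Roughly, \textsf{a hypersurface whose Gauss map has small rank cuts projective space into no more pieces than a hyperplane arrangement of comparable degree.} The reason is that its equation is a product of $D$ algebraic functions, each of bounded complexity. When Bezout's theorem is applied to $j$ of these factors, every solution is counted $j!$ times, and dividing by $j!$ removes the logarithm. The same theorem applies to any Newton polytope and allows a comparison with the secondary fan (theorem \ref{toric}).

In section 4 we localize near a large complex limit to show that, for compact hypersurfaces in $\R^n$, the growth rate exists: \textsf{the number of their types in degree at most $d$ is $\exp((h_n+o(1))d^n)$, where $h_n>0$ and $h_n=(\log n!+O(n))/n!$} (theorem \ref{limit}).

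\medskip\noindent{\bf Note on the literature:} The counting problem was studied by Orevkov and Kharlamov \cite{OK}. They proved that $\log I_2(d)$ has order $d^2$, and they also discussed rigid isotopy and higher dimension. For $R_n(d)$ with $n\geq2$, and for $I_n(d)$ with $n\geq3$, the upper bounds for the logarithm known to us are those of order $d^n\log d$ that follow from \cite{Mi}. A lower bound of order $d^n$ is not the new point of section 2; its purpose is to reach the leading term in (\ref{main}). Distinguishing hypersurfaces by trees of nested ovals is an idea from \cite{OK}, and counting polynomials by their signs on a finite set is standard in the theory of threshold functions \cite{Co}. Section 3 starts from the theorem of Dimca and Papadima \cite{DP} on gradient maps, used along a flag as in Huh \cite{Hu}. Writing a discriminant as a product of critical values is classical, and our source for discriminants and the secondary fan is \cite{GKZ}. The localization in section 4 is a simple case of Viro's method, which also underlies \cite{Ru}. To our knowledge, theorems \ref{gauss}, \ref{proj}, \ref{toric} and \ref{limit} are new.

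\medskip\noindent{\bf Note on notation:} Throughout, $q=\min(n,d)$, and $\Delta_n$ is the standard simplex in $\R^n$. We regard $\R^n$ as the chart $x_0=1$ of $\RP^n$.

\section{The construction for hypersurfaces in $\RP^n$}
The hypersurfaces in this section consist of disjoint spheres, each bounding a ball in $\R^n$, together with one component close to the hyperplane at infinity when $d$ is odd. Inclusion of the balls orders the spheres. The spheres immediately inside a given one are called its {\it children}, and the resulting forest is the {\it nest} of the hypersurface. For $n\geq2$, the ball is the only simply connected side of such a sphere. Hence the nest is an invariant of the pair $(\RP^n,X(\R))$.

Let $d\geq28$, and let $m=2^L$ be the largest power of $2$ with $14m\leq d$. Thus $m\geq2$ and $m>d/28$. Put
\[
M=m^n,\qquad N'=\#\{a\in\Z^n:\ 0\leq a_i<m,\ a_1+\cdots+a_n\leq d\}.
\]

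\begin{theorem}\label{nests}
For $n\geq2$ and $d\geq28$, there are
\[
T_n(d)=2\sum_{k=0}^{N'-1}\binom{M-1}{k}
\]
nonsingular real hypersurfaces of degree $d$ in $\RP^n$ with pairwise non-isomorphic nests. In each of them one sphere encloses all the other spheres. When $d$ is even, they lie in $\R^n$.
\end{theorem}

We first look at the basic building block. For a finite set $S\subset\R$, put
\[
P_S(y)=\prod_{s\in S}(y-s),\qquad Q_S(x)=\sum_{i=1}^nP_S(x_i)^2 .
\]
The form $Q_S$ has degree $2|S|$. Its real zeros in $\RP^n$ are the points of the grid $S^n$, and each of them is a nondegenerate minimum. Suppose that $\deg g\leq2|S|$ and that $g$ has no zero on the grid. By the Morse lemma, for small $\epsilon>0$ the real zero set of $Q_S-\epsilon g$ consists of one small sphere around each grid point where $g>0$.

Different choices of $g$ give many different sets of spheres, but the nest only remembers how many spheres there are. We therefore add a fixed frame that gives every grid point an address.

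\medskip\noindent{\bf Example:} Take $n=2$ and a $2\times2$ grid. Draw an oval around each grid point, and put $1,2,3,4$ empty ovals, called markers, inside these four ovals respectively. No symmetry of the nest can now exchange two grid points. For a $4\times4$ grid, put a copy of the same picture inside each of the four ovals. The degree needed for one level is proportional to the side of its grid, so the total degree is a geometric series.

\begin{lm}\label{frame}
There are a real polynomial $\Phi_0$ of even degree less than $12m$, with positive definite top form, and a set $S\subset\R$ of $m$ numbers, with the following properties. The zero set of $\Phi_0$ is a union of disjoint spheres, one of which encloses the others. It avoids $S^n$, and $d\Phi_0\neq0$ along it. If a small sphere is added around each point of a subset of $S^n$, the resulting nest determines the subset.
\end{lm}
\pf For $\ell=0,\dots,L$ we choose distinct numbers $a_w$ indexed by the binary words $w$ of length $\ell$, starting with $a_\emptyset=0$. Suppose they are chosen for length $\ell$. Let $S_\ell$ be their set, and put $C_\ell=Q_{S_\ell}-\epsilon$ with $\epsilon$ small. Its zero set bounds small balls $B_{\bf w}$, indexed by the $n$-tuples ${\bf w}=(w_1,\dots,w_n)$ of words of length $\ell$. These are the {\it containers} of level $\ell$.

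For each $w$ choose four distinct numbers $a_{w0},a_{w1},b_{w0},b_{w1}$ near $a_w$. Take them so near that $B_{\bf w}$ contains every point whose $i$-th coordinate, for each $i$, is one of the four numbers attached to $w_i$.

For $\ell\geq1$, let $S'_\ell$ be the set of the $2^{\ell+1}$ numbers $b_{w\eta}$, $\eta\in\{0,1\}$. Choose a polynomial $\theta$ of degree less than $2^{\ell+1}$ with
\[
\theta(b_{w\eta})=(\mbox{last digit of }w)-\eta ,
\]
and put
\[
M_\ell=Q_{S'_\ell}-\epsilon'\Big(\frac12+\sum_{i=1}^n2^{i-1}\theta(x_i)\Big)
\]
with $\epsilon'>0$ small. For $\beta\in\{0,1\}^n$ write $v(\beta)=\sum2^{i-1}\beta_i$, and let $\beta({\bf w})$ be the vector of last digits of ${\bf w}$. At the point $(b_{w_1\eta_1},\dots,b_{w_n\eta_n})$, the expression in parentheses equals $\frac12+v(\beta({\bf w}))-v(\eta)$. So $M_\ell$ has exactly $v(\beta({\bf w}))+1$ small spheres in $B_{\bf w}$, which we call markers. One of them surrounds the point with $\eta=0$. The markers do not enclose points of the next grid $S_{\ell+1}^n$. We take the containers of level $\ell+1$ small enough to avoid the markers and to lie in the containers of level $\ell$.

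Let $\Phi_0=\prod_{\ell=0}^LC_\ell\prod_{\ell=1}^LM_\ell$. Its degree is $(4m-2)+(8m-8)$. Let $S=\{b_{w0}:|w|=L\}$. Each container of level $L$ holds one point of $S^n$, and that point lies inside a marker.

Now add spheres around some points of $S^n$. The container of level $0$ is the root of the nest. For $\ell<L$, the children of a container of level $\ell$ are $2^n$ containers, which have children, and markers, which have none. So the nest determines which spheres are containers of each level. The number of children of $B_{\bf w}$ is $2^n+v(\beta({\bf w}))+1$ for $1\leq\ell<L$, and $v(\beta({\bf w}))+1$ for $\ell=L$. Hence the nest determines $\beta({\bf w})$, and by induction on $\ell$ it determines ${\bf w}$. Finally, a sphere was added in a container of level $L$ exactly when that container has a grandchild.
\eop

The points of a grid satisfy many linear dependencies, which limit the possible signs of $g$. We remove the unnecessary dependencies by moving the points slightly.

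\begin{lm}\label{signs}
There are real polynomials $P_1,\dots,P_n$ of degree $m$, with $P_i$ arbitrarily close to $P_S(x_i)$, such that real polynomials of degree at most $d$ realize exactly $T_n(d)$ vectors of nonzero signs on the common zero set $\Gamma$ of the $P_i$.
\end{lm}
\pf For $P_i$ close to $P_S(x_i)$, the set $\Gamma$ is a transverse complete intersection of $M$ real points close to $S^n$, with no point at infinity. By the Koszul resolution, the polynomials of degree at most $d$ restrict to a space of functions on $\Gamma$ whose dimension is the coefficient of $t^d$ in $(1-t^m)^n/(1-t)^{n+1}$. This coefficient is $N'$.

We use the uniform position theorem \cite[Chapter III, \S1]{ACGH}. It says that for a general hyperplane section of an irreducible complex projective curve, all subsets of the same size impose the same number of conditions on a given linear system. Apply it to the curve $P_1=\cdots=P_{n-1}=0$, which is smooth and irreducible for general $P_i$, embedded by the forms of degree $m$. It follows that for $(P_1,\dots,P_n)$ in a nonempty Zariski open set, any $N'$ points of $\Gamma$ impose independent conditions. This open set contains real points arbitrarily close to any given real point.

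The sign vectors then correspond to the chambers of $M$ hyperplanes through the origin of $\R^{N'}$, any $N'$ of which are independent. By Schl\"afli's formula \cite{Co}, there are $T_n(d)$ chambers.
\eop

\noindent{\bf Proof of theorem \ref{nests}:} Homogenize $\Phi_0$. Multiply it by a power of $x_0^2+\cdots+x_n^2$, and also by $x_0$ if $d$ is odd, to get a form $\Phi$ of degree $d-2m$. This is possible because $14m\leq d$. Consider
\[
\Phi\cdot\sum_{i=1}^nP_i^2-\epsilon g ,
\]
where $g$ is a form of degree $d$ with no zero on $\Gamma$. For small $\epsilon>0$, its real zero set consists of a small deformation of $\{\Phi=0\}$ and one small sphere around each $p\in\Gamma$ with $\Phi(p)g(p)>0$. A further small perturbation makes the hypersurface nonsingular over $\C$. By lemma \ref{frame}, the nest determines the signs of $g$ on $\Gamma$. By lemma \ref{signs}, there are $T_n(d)$ choices of these signs.
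\eop

\begin{prop}\label{lower}
There is an absolute constant $C$ such that, for $n\geq2$ and $d\geq28$,
\[
\log T_n(d)\geq\Big(\frac d{28n}\Big)^n\log2\quad\mbox{and}\quad\log T_n(d)\geq nN(\log q-C).
\]
\end{prop}
\pf Since $M\geq N'$, we have $T_n(d)\geq2^{N'}$. Every $a$ with $0\leq a_i<d/28n$ is counted by $N'$. This gives the first inequality.

For the second we may assume that $q$ is large. We have
\[
T_n(d)\geq\binom{M-1}{N'-1}\geq\Big(\frac M{N}\Big)^{N'-1},\qquad
\frac MN\geq\Big(\frac d{28}\cdot\frac n{e(n+d)}\Big)^n\geq\Big(\frac q{56e}\Big)^n .
\]
Counting the exponent vectors with some $a_i\geq m$ gives
\[
1-\frac{N'}N\leq\frac nN\binom{n+d-m}{n}\leq n\min\left\{\Big(1-\frac m{n+d}\Big)^n,\ \Big(\frac d{n+d}\Big)^m\right\}.
\]
The right side is at most $ne^{-n/56}$ when $d\geq n$, and at most $d\,2^{1-m}$ when $d<n$. In both cases it is $O(1/q)$. Since $N\geq q$, we get $N'-1\geq N(1-O(1/q))$, and the inequality follows.
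\eop

\section{Gauss map and chambers}
Let $E$ be a complex vector space of dimension $N\geq2$. Let $h$ be a reduced homogeneous polynomial of degree $D\geq1$ on $E$, and put $U=\PP(E)\setminus\{h=0\}$.

For $0\leq r\leq N-2$, the {\bf polar degree} $\delta_r$ is the number of smooth points $[u]$ of $\{h=0\}$ that lie in a generic $\PP^{r+1}\subset\PP(E)$ and satisfy
\[
dh(u)(v_1)=\cdots=dh(u)(v_r)=0
\]
for generic $v_1,\dots,v_r\in E$. We put $\delta_r=0$ for $r>N-2$, and $\delta=\sum_r\delta_r$. The polar degrees are the multidegrees of the conormal variety, and they are additive over the components of $\{h=0\}$. We have $\delta_0=D$. Moreover $\delta_r=0$ as soon as $r$ exceeds the dimension of the image of the Gauss map $[u]\mapsto[dh(u)]$.

We will use the following form of Bezout's theorem three times. It is important that no multinomial coefficients appear in it. Let $Y$ be a smooth quasi-projective variety of pure dimension $k$, with morphisms $p_i:Y\rightarrow V_i$ to vector spaces, $1\leq i\leq l$. For $\kappa=(k_1,\dots,k_l)$ with $\sum k_i=k$ and $0\leq k_i\leq\dim V_i$, put
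\[
d_\kappa=\#\{y\in Y:\ p_i(y)\in\Lambda_i\mbox{ for all }i\},
\]
where $\Lambda_i\subset V_i$ is a generic affine subspace of codimension $k_i$. By Kleiman's transversality theorem \cite{Kl}, this number is finite.

\begin{lm}\label{bezout}
A system of $k$ affine linear equations in $(p_1,\dots,p_l)$ has at most $\sum_\kappa d_\kappa$ isolated solutions in $Y$.
\end{lm}
\pf An isolated solution of $k$ holomorphic equations in $k$ variables persists under small perturbations of the equations. So we may assume that the equations define an affine subspace $\Lambda\subset\prod V_i$ of codimension $k$. Let $\bar\Lambda$ be its closure in $\Pi=\prod\PP(V_i\oplus\C)$. Write its class as $\sum a_\kappa H_1^{k_1}\cdots H_l^{k_l}$, where the $H_i$ are the hyperplane classes.

The coefficient $a_\kappa$ counts the points where $\bar\Lambda$ meets a generic product of projective subspaces of dimensions $k_i$. By \cite{Kl}, this intersection is transverse and lies in $\Lambda$. It is therefore a finite affine subspace, and $a_\kappa\leq1$.

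Choose a projective compactification $\bar Y$ of $Y$ on which $(p_1,\dots,p_l)$ extends to a morphism to $\Pi$. Let $\gamma$ be a generic element of $\prod{\rm PGL}(V_i\oplus\C)$. By \cite{Kl} again, the preimage of $\gamma\bar\Lambda$ in $\bar Y$ consists of $\sum a_\kappa d_\kappa$ points. When $\gamma$ is close to the identity, each isolated solution of the original system has one of these points near it.
\eop

Fix $g\in E$ with $h(g)\neq0$. Let $\Omega$ be the set of $f\in E$ for which the polynomial $t\mapsto h(f-tg)$ has $D$ distinct nonzero roots $t_1,\dots,t_D$. Since $h$ is reduced, $\Omega$ is a nonempty Zariski open set. Locally on $\Omega$, the $t_i$ are holomorphic functions of $f$, and $h(f)=h(g)\,t_1\cdots t_D$. Hence
\begin{equation}\label{dlog}
d\log h=p_1+\cdots+p_D,\qquad p_i=d\log t_i\in E^*.
\end{equation}
For a root $t$, put $u=f-tg$. This is a smooth point of the cone $\{h=0\}$. Implicit differentiation gives
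\begin{equation}\label{dt}
p=d\log t=\frac{\xi}{t},\qquad\mbox{where }\xi=\frac{dh(u)}{dh(u)(g)} .
\end{equation}
In particular $p_i(g)=1/t_i$, so the $p_i$ are distinct.

Let $Z$ be the variety of pairs $(f,p)$ with $f\in\Omega$ and $p$ one of the $p_i$. It is an unramified cover of $\Omega$ of degree $D$. For a generic affine subspace $\Lambda\subset E^*$ of codimension $r$, $1\leq r\leq N$, the variety
\[
Z_\Lambda=\{(f,p)\in Z:\ p\in\Lambda\}
\]
is smooth of pure dimension $N-r$, or empty. Let $\gamma_r$ be the number of its points for which $f$ lies in a generic affine $r$-plane of $E$.

\begin{lm}\label{one}
$\gamma_r\leq\delta_{r-1}+\delta_r$.
\end{lm}
\pf We can write $\Lambda=\{p(v_1)=1,\ p(v_2)=\cdots=p(v_r)=0\}$ with generic $v_i\in E$. By (\ref{dt}), on $Z_\Lambda$ we have
\[
t=\xi(v_1),\qquad\xi(v_2)=\cdots=\xi(v_r)=0 .
\]
So a point of $Z_\Lambda$ is determined by $u$. The $N-r$ equations imposed on $f=u+tg$ are affine linear in $(u,t)$. Apply lemma \ref{bezout} to the two morphisms $u$ and $t$. At most two terms occur.

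In the first, $u$ lies in a generic affine $r$-plane. Then $[u]$ lies in a generic $\PP^r$, and $dh(u)$ kills $v_2,\dots,v_r$. This term is at most $\delta_{r-1}$.

In the second, $u$ lies in a generic affine $(r+1)$-plane and $t$ takes a generic value $t_0$. Then $dh(u)$ also kills $v_1-t_0g$. This term is at most $\delta_r$.

If the plane in either term is all of $E$, there are $N-1$ generic conditions on $dh(u)$. That term is then zero, because the image of the Gauss map has dimension at most $N-2$.
\eop

\begin{prop}\label{many}
Let $W\subset E$ be a generic linear subspace of dimension $k$, $1\leq k\leq N$. Let $\mu_k$ be the degree of the gradient map $\PP(W)\setminus\{h=0\}\rightarrow\PP(W^*)$ of $h|_W$, taken to be zero if this map is not dominant. Then $\mu_k$ is at most the coefficient of $s^k$ in
\[
\exp\Big(\sum_{r\geq1}(\delta_{r-1}+\delta_r)s^r\Big).
\]
\end{prop}
\pf The map $d\log h$ is homogeneous of degree $-1$. So $\mu_k$ is the number of $f\in W$ with $d\log h(f)|_W=c$, for generic $c\in W^*$. Since $W\setminus\Omega$ has dimension less than $k$, all these solutions lie in $\Omega$.

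Let $Y$ be the variety of tuples $(f,p_1,\dots,p_D)$, where $f\in W\cap\Omega$ and the $p_i$ are listed in any order. It is an unramified cover of $W\cap\Omega$ of degree $D!$. By (\ref{dlog}), the $k$ affine linear equations $(p_1+\cdots+p_D)|_W=c$ have exactly $D!\,\mu_k$ solutions in $Y$. Lemma \ref{bezout} gives
\begin{equation}\label{sum}
D!\,\mu_k\leq\sum_{k_1+\cdots+k_D=k}d_{(k_1,\dots,k_D)} .
\end{equation}

Fix $\kappa$ with exactly $j$ nonzero entries, say $k_1,\dots,k_j$. The order of $p_{j+1},\dots,p_D$ is unrestricted. So $d_\kappa/(D-j)!$ is the number of points
\[
\big((f_1,p_1),\dots,(f_j,p_j)\big)\in Z_{\Lambda_1}\times\cdots\times Z_{\Lambda_j}
\]
with distinct $p_i$ that satisfy
\begin{equation}\label{diag}
f_1=\cdots=f_j\in W .
\end{equation}
These points are finite in number, and distinctness is an open condition. They are therefore isolated solutions of (\ref{diag}).

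The product has dimension $jN-k$, and (\ref{diag}) consists of $(j-1)N+(N-k)=jN-k$ linear equations in $f_1,\dots,f_j$. Apply lemma \ref{bezout} to the morphisms $f_1,\dots,f_j$. A term can be nonzero only if it imposes exactly $\dim Z_{\Lambda_i}$ conditions on each $f_i$. Hence
\[
d_\kappa\leq(D-j)!\,\gamma_{k_1}\cdots\gamma_{k_j}.
\]
There are $\binom Dj$ choices for the positions of the nonzero entries, and $\binom Dj(D-j)!/D!=1/j!$. So (\ref{sum}) gives
\[
\mu_k\leq\sum_{j\geq1}\frac1{j!}\sum_{\substack{k_1+\cdots+k_j=k\\k_i\geq1}}\gamma_{k_1}\cdots\gamma_{k_j}.
\]
The right side is the coefficient of $s^k$ in $\exp(\sum\gamma_rs^r)$. Now apply lemma \ref{one}.
\eop

\begin{theorem}\label{gauss}
$U$ has the homotopy type of a CW complex whose number of cells is at most
\begin{equation}\label{bound}
s^{-N}\exp\Big(\sum_{r\geq1}(\delta_{r-1}+\delta_r)s^r\Big)
\end{equation}
for every $0<s\leq1$. In particular, the number of cells is at most
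\begin{equation}\label{simple}
e^N\Big(1+\frac{2\delta}N\Big)^N .
\end{equation}
If $h$ is real, the same numbers bound $\dim H_*(U(\R);\Z/2)$, and hence the number of components of $U(\R)$.
\end{theorem}
\pf By \cite[Theorem 1]{DP}, the complement of a hypersurface in $\CP^{k-1}$ is obtained, up to homotopy, from its generic hyperplane section by attaching cells of dimension $k-1$. The number of these cells is the degree of the gradient map. Applying this along a generic flag, we get a CW complex for $U$ with $\mu_1+\cdots+\mu_N$ cells.

For $0<s\leq1$ this sum is at most $s^{-N}\sum\mu_ks^k$, so proposition \ref{many} gives (\ref{bound}). The exponent in (\ref{bound}) is at most $2\delta s$. Taking $s=N/(N+2\delta)$ gives (\ref{simple}). The last statement is the Smith inequality
\[
\dim H_*(U(\R);\Z/2)\leq\dim H_*(U(\C);\Z/2)
\]
for complex conjugation.
\eop

\noindent{\bf Example:} For an arrangement of $D\geq N$ hyperplanes, $\delta_r=0$ for $r\geq1$. With $s=N/D$, formula (\ref{bound}) is the familiar bound $(eD/N)^N$. For a smooth hypersurface of degree $D$, we have $\delta_r=D(D-1)^r$, and the theorem does not improve on Milnor--Thom. Discriminants behave like the first example.

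\subsection{Hypersurfaces of given degree}
Let $E$ be the space of forms of degree $d\geq2$ in $n+1$ variables, and let $h$ be the discriminant. The hypersurface $\{h=0\}$ is dual to the Veronese variety. By biduality \cite[Chapter 1]{GKZ}, its conormal variety is
\[
\{([f],x)\in\PP(E)\times\CP^n:\ \partial_0f(x)=\cdots=\partial_nf(x)=0\},
\]
where $x$ stands for evaluation at $x$. This is a transverse intersection of $n+1$ divisors of bidegree $(1,d-1)$. A linear condition on the evaluation functional has bidegree $(0,d)$. Therefore
\begin{equation}\label{ver}
\delta_r=\binom{n+1}{r+1}(d-1)^{n-r}d^r,\qquad\delta\leq2^{n+1}d^n .
\end{equation}

\begin{theorem}\label{proj}
\begin{enumerate}
\item[(i)] There is an absolute constant $C$ such that, for all $n,d\geq2$,
\begin{align*}
nN(\log q-C)&\leq\log I_n(d)\leq\log R_n(d)\\
&\leq\log B_n(d)\leq nN(\log q+C).
\end{align*}
\item[(ii)] For each $n\geq2$ there are constants $c_n,C_n>0$ such that, for $d\geq28$,
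\[
c_nd^n\leq\log I_n(d)\leq\log R_n(d)\leq\log B_n(d)\leq C_nd^n .
\]
\item[(iii)] For large $d$, there are at most $6^{d^2}$ rigid isotopy classes of nonsingular real plane curves of degree $d$.
\end{enumerate}
\end{theorem}
\pf We have $d^n/N\leq\min(n!,d^n)\leq q^n$. By (\ref{simple}) and (\ref{ver}),
\[
B_n(d)\leq\big(e\,2^{n+3}q^n\big)^N .
\]
This gives the upper bounds in (i) and (ii). The lower bounds follow from theorem \ref{nests} and proposition \ref{lower}. For $d<28$, the lower bound in (i) is trivial once $C\geq\log28$.

For $n=2$, the exponent in (\ref{bound}) is at most $d^2(6s+4s^2+s^3)$. Taking $s=1/13$ gives
\[
\log B_2(d)\leq N\log13+0.486\,d^2=(1.768\ldots+o(1))\,d^2 .
\]
Since $\log6>1.79$, this proves (iii).
\eop

\noindent{\bf Remark:} The upper bound extends to singular real algebraic sets. Suppose $X\subset\RP^n$ is defined by any number of forms of degree $d$, and let $Q$ be the sum of their squares. For small $\epsilon>0$, the set $\{Q\leq\epsilon|x|^{2d}\}$ has smooth boundary and is homotopy equivalent to $X$ \cite{Du}. So there are at most $2R_n(2d)=e^{O(d^n)}$ homotopy types of such sets, for fixed $n$.

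\subsection{Newton polytope and secondary fan}
Let $A\subset\Z^n$ be a set of $N$ points whose convex hull $\Delta$ has dimension $n$, and put $V=n!\,{\rm vol}(\Delta)$. A polynomial $f=\sum_{a\in A}c_ax^a$ is {\bf nondegenerate} if, for every face $F$ of $\Delta$, the truncation of $f$ to $F$ has no singular zero in $(\C^*)^n$. Here the vertices and $\Delta$ itself count as faces. Let $U_A\subset\CP^{N-1}$ be the space of nondegenerate polynomials.

We recall three facts from \cite[Chapter 10]{GKZ}.
\begin{itemize}
\item The complement of $U_A$ is the zero set of the principal $A$-determinant, which has degree $(n+1)V$.
\item Each of its components is the dual variety of the toric variety $X_F$ of $A\cap F$, for some face $F$.
\item The vertices of its Newton polytope correspond to the maximal cones of the secondary fan, that is, to the regular triangulations of $A$.
\end{itemize}
The maximal cones give the large complex limit points of \cite{Ru}. Let $\tau(A)$ be their number.

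\begin{theorem}\label{toric}
For every $A$,
\[
\dim H_*(U_A(\R);\Z/2)\leq\dim H_*(U_A(\C);\Z/2)\leq e^N\Big(1+\frac{2\cdot3^{n+1}V}{N}\Big)^N .
\]
Let $\Delta$ be a fixed lattice polytope of dimension $n\geq2$, and let $A=d\Delta\cap\Z^n$. Then, as $d\rightarrow\infty$, the logarithms of the three numbers
\[
\tau(A),\qquad\#\pi_0(U_A(\R)),\qquad\dim H_*(U_A(\C);\Z/2)
\]
all have order $d^n$.
\end{theorem}
\pf Let $F$ be a face of dimension $j$ whose dual variety is a hypersurface, and let $V_F$ be its normalized lattice volume. Then $\deg X_F\leq V_F$. By biduality, the polar degree $\delta_r$ of this hypersurface counts isolated solutions in $\PP^{r+1}\times X_F$, lying over the open orbit, of the following equations.
\begin{itemize}
\item There are $j+1$ equations of bidegree $(1,1)$, saying that the truncation of $f$ and its logarithmic derivatives vanish at the point.
\item There are $r$ generic equations of bidegree $(0,1)$.
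\end{itemize}
By Bezout's theorem, $\delta_r\leq\binom{j+1}{r+1}V_F$. So $F$ contributes at most $2^{j+1}V_F$ to $\delta$.

Triangulate $\Delta$ by lattice simplices. Each $j$-simplex lying in a $j$-dimensional face of $\Delta$ is a face of an $n$-simplex of at least the same normalized volume. Hence
\[
\sum_{\dim F=j}V_F\leq\binom{n+1}{j+1}V,\qquad\mbox{and so}\qquad\delta\leq3^{n+1}V .
\]
The first assertion now follows from theorem \ref{gauss}.

For $A=d\Delta\cap\Z^n$, both $N$ and $V$ have order $d^n$. The number $\tau(A)$ is at most the number of monomials of degree $(n+1)V$ in $N$ variables, which is at most $2^{(n+1)V+N}$. Conversely, every subset of $A$ containing the vertices of $d\Delta$ is the vertex set of a regular triangulation: lift it to a slightly perturbed paraboloid. So $\tau(A)\geq2^{N-O(1)}$.

It remains to bound the number of real components from below. For some $c>0$ and all large $d$, the polytope $d\Delta$ contains a lattice translate of $d'\Delta_n$ with $d'\geq cd$ even. Take the hypersurfaces of degree $d'$ from theorem \ref{nests} and translate them into the positive orthant. Multiply their equations by a monomial, and perturb them into $U_A(\R)$. The outermost sphere and the nest inside it survive, although other components may appear outside.

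The topology of the pair $((\R^*)^n,\{f=0\})$ is constant on each component of $U_A(\R)$. Indeed, in a suitable smooth toric compactification, these hypersurfaces are smooth and transverse to all boundary strata. By \cite{Mi}, the number of components of $\{f=0\}$ is bounded by a polynomial in $d$. So each component of $U_A(\R)$ accounts for at most polynomially many of our $T_n(d')$ nests. Proposition \ref{lower} finishes the proof.
\eop

\noindent{\bf Remark:} Thus the number of large complex limit points gives the size of the homology of the whole space of nondegenerate hypersurfaces, up to a constant factor in the exponent. We do not claim that every chamber contains a hypersurface near such a point.

\section{Large complex limit and growth rate}
In this section $n\geq2$ is fixed, and all constants depend only on $n$. Let ${\cal K}(d)$ be the set of real polynomials on $\R^n$ of degree at most $d$ that are positive outside a compact set and have $0$ as a regular value. Let $K_n(d)$ be the number of diffeomorphism types of the pairs $(\R^n,\{f=0\})$ with $f\in{\cal K}(d)$.

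Near a large complex limit we can place many such hypersurfaces side by side. A frame, much as in section 2, keeps track of their positions.

\begin{prop}\label{glue}
There is a constant $C$ such that, for every $d$,
\[
\liminf_{d''\rightarrow\infty}\frac{\log K_n(d'')}{(d'')^n}\geq\frac{\log K_n(d)-C}{(d+C)^n}.
\]
\end{prop}
\pf Let $k$ be large, and put $d'=d+n+1$. The hyperplanes $a_i\in\Z$ and $a_i-a_j\in\Z$ cut $\R^n$ into unimodular simplices. Let $\Sigma$ be the set of those contained in $k\Delta_n$, so that $|\Sigma|\geq k^n-O(k^{n-1})$.

Let $\varphi$ be the piecewise linear function that interpolates $y^2$ at the integers, and put
\[
\nu(a)=\sum_i\varphi(a_i)+\sum_{i<j}\varphi(a_i-a_j).
\]
The function $\nu$ is convex, and its domains of linearity are exactly these simplices. For $\sigma\in\Sigma$, write $d'\nu(a/d')=\langle c_\sigma,a\rangle+b_\sigma$ on $d'\sigma$. The $c_\sigma$ are distinct integer vectors with entries of size $O(k)$.

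Choose one polynomial in ${\cal K}(d)$ of each type, translated so that the set where it is nonpositive lies in the open positive orthant ${\cal O}$. Assign one of these polynomials $f_\sigma$ to each $\sigma\in\Sigma$. There are $K_n(d)^{|\Sigma|}$ assignments. If $\sigma$ has vertices $v_0,\dots,v_n$, put
\[
g_\sigma(x)=x^{d'v_0}\,y_1\cdots y_n\,f_\sigma(y),\qquad y_i=x^{v_i-v_0}.
\]
The exponents of $g_\sigma$ lie in the interior of $d'\sigma$. The map $x\mapsto y$ is a diffeomorphism of ${\cal O}$, so $g_\sigma$ is positive outside a compact subset of ${\cal O}$. For $t>0$, put
\[
F_t(x)=\sum_{\sigma\in\Sigma}t^{b_\sigma}g_\sigma(t^{c_\sigma}x),
\]
where $t^{c_\sigma}$ acts on each coordinate. This is a polynomial of degree at most $d'k$.

By the convexity of $\nu$, the difference $t^{-b_\sigma}F_t(t^{-c_\sigma}x)-g_\sigma(x)$ involves only positive powers of $t$. Also, outside the rescaled compact sets, every summand of $F_t$ is positive on ${\cal O}$. So for small $t$, the zero set of $F_t$ in ${\cal O}$ is a disjoint union of blocks $t^{-c_\sigma}Z_\sigma$, where $Z_\sigma$ is a small isotopic deformation of $\{g_\sigma=0\}\cap{\cal O}$.

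Next we build the frame. Consider the walls $x_i=t^{j+1/2}$, where $j$ runs through $2^L+1$ consecutive integers. For small $t$ and a suitable $2^L=O(k)$, these walls cut out $2^{nL}$ bounded boxes in ${\cal O}$, and the blocks lie in distinct boxes.

For $0\leq\ell\leq L$, keep every $2^{L-\ell}$-th wall in each direction, including the first and the last. Let $W_\ell$ be the product of their equations. In each bounded box cut out by these walls, $\log W_\ell^2$ is strictly concave. So for small $\epsilon_\ell>0$, the set $\{W_\ell^2=\epsilon_\ell\}$ meets the box in a single convex sphere, which exhausts the box as $\epsilon_\ell\rightarrow0$. Choose $\epsilon_L,\dots,\epsilon_0$ in this order, so that each sphere encloses everything already constructed in its box. These spheres form a complete $2^n$-ary tree of depth $L$.

The polynomial $G=\prod_\ell(W_\ell^2-\epsilon_\ell)$ has degree $O(k)$. Consider
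\[
F_tG+\epsilon(1+|x|^2)^l,
\]
where $2l$ is the least even number above $\deg F_tG$, and $\epsilon>0$ is small and generic. By Sard's theorem, this polynomial lies in ${\cal K}((d+C)k)$ for a suitable constant $C$. The root sphere and everything inside it survive the perturbation.

The interior of the leaf sphere around the block $\sigma$, together with that block, is diffeomorphic to $(\R^n,\{f_\sigma=0\})$. To see this, note that an open convex set can be stretched onto any larger open convex set while keeping a given compact convex subset fixed. Apply this to the interior of the sphere inside ${\cal O}$, pass to the coordinates $y$, and apply it again to ${\cal O}\subset\R^n$.

Now suppose that two assignments give diffeomorphic pairs, by a diffeomorphism that matches the root spheres. It induces an automorphism of the tree, and the second assignment is determined by the first together with this automorphism. The tree has at most $((2^n)!)^{2^{nL}}=e^{O(k^n)}$ automorphisms. By \cite{Mi}, a given pair has at most $O(((d+C)k)^n)$ components that could be the root sphere. Hence
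\[
\log K_n((d+C)k)\geq|\Sigma|\log K_n(d)-O(k^n)-O(\log((d+C)k)).
\]
Since $K_n$ is nondecreasing, letting $k\rightarrow\infty$ and enlarging $C$ proves the proposition.
\eop

\begin{theorem}\label{limit}
For every $n\geq2$, the limit
\[
h_n=\lim_{d\rightarrow\infty}\frac{\log K_n(d)}{d^n}
\]
exists, and $0<h_n<\infty$. Moreover, $|n!\,h_n-\log n!|\leq Cn$ for an absolute constant $C$.
\end{theorem}
\pf Let $f\in{\cal K}(d)$, and let $2l\in\{d+1,d+2\}$. Adding $\epsilon|x|^{2l}$ to $f$, for small $\epsilon>0$, changes its zero set only by an isotopy. The same is true of a further small perturbation into $U_A(\R)$, where $A=2l\Delta_n\cap\Z^n$.

Along a path in $U_A(\R)$, the projective hypersurfaces stay nonsingular and transverse to the hyperplane at infinity. So they stay disjoint from it, and they are isotopic in $\R^n$. Thus $K_n(d)\leq\#\pi_0(U_A(\R))$. Here $|A|\sim d^n/n!$ and $V\sim d^n$, so theorem \ref{toric} gives
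\[
\limsup_{d\rightarrow\infty}\frac{\log K_n(d)}{d^n}\leq\frac{1+\log(1+2\cdot3^{n+1}n!)}{n!}.
\]

Let $d\rightarrow\infty$ in proposition \ref{glue} along a sequence realizing this upper limit. The lower limit is then at least the upper limit, so $h_n$ exists. For even $d\geq28$, theorem \ref{nests} gives $K_n(d)\geq T_n(d)$. By proposition \ref{lower}, $h_n>0$ and $n!\,h_n\geq n(\log n-C)$. Since $\log n!=n\log n+O(n)$, the theorem follows.
\eop

\noindent{\bf Remark:} We do not know the value of $h_n$ for any $n\geq2$. Nor do we know whether $\log I_n(d)/d^n$ and $\log R_n(d)/d^n$ converge for fixed $n$. By theorem \ref{proj}, all their limit points are positive and have the form $(\log n!+O(n))/n!$.

\end{document}
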